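\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Mass with negatively curved infinity]{The sharp mass bound and the negative mass Penrose inequality for negatively curved infinity in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

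\begin{abstract}
Consider an asymptotically locally hyperbolic manifold of dimension $n+1\geq3$, with scalar curvature at least $-n(n+1)$ and weakly trapped boundary, which retracts to a negatively curved Einstein conformal infinity. We prove that its mass is at least that of the extremal Kottler metric. We also prove the Penrose inequality of Gibbons and Chru\'sciel--Simon for all masses below an explicit positive constant. There is no spin assumption and no upper bound on the dimension. The proof combines a circle warping with a volume comparison theorem, obtained from the polar decomposition of the differential of a map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Mass and the Penrose inequality}
The positive mass theorem was proved by Schoen and Yau \cite{SY} with minimal hypersurfaces and by Witten \cite{Wit} with spinors. In high dimensions the first method has to deal with singularities. Bi, Hao, He, Shi and Zhu \cite{BHHSZ} reached dimension $19$ by combining circle warpings with a conformal blow-up, and Brendle and Wang \cite{BW} then carried the blow-up method to all dimensions.

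For a negative cosmological constant, the mass was defined by Wang \cite{Wang} and by Chru\'sciel and Herzlich \cite{CH}. When the conformal infinity is negatively curved, the mass can be negative. Neither classical method applies directly: the extremal model has no Killing spinors, and its cross-sections have negative scalar curvature. Gibbons \cite{Gib} and Chru\'sciel and Simon \cite{CS} proposed a Penrose inequality for this situation. Lee and Neves \cite{LN} proved a three-dimensional version, in which the mass is replaced by the supremum of a nonpositive mass aspect. Their proof uses inverse mean curvature flow and the Gauss--Bonnet theorem. Here we treat the total mass in every dimension.

Fix $n\geq2$ and a closed connected manifold $(\Sigma^n,h)$ with $\Ric_h=-(n-1)h$ and negative sectional curvature. Closed hyperbolic manifolds are the basic examples. Put
$$b=\frac{\mathrm dr^2}{r^2-1}+r^2h,\qquad N_b=\sqrt{r^2-1}.$$

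\begin{definition}\label{Def: ALH}
A connected Riemannian manifold $(X^{n+1},g)$ with nonempty compact boundary is \emph{asymptotically locally hyperbolic} (ALH) with infinity $\Sigma$ if
\begin{itemize}
\item the complement of a compact set is identified with $(r_1,\infty)\times\Sigma$;
\item the tensor $e=g-b$ satisfies $|e|+|\nabla e|+|\nabla^2e|=O(r^{-\tau})$ with respect to $b$, for some $\tau>\frac{n+1}2$;
\item $r(R_g+n(n+1))$ is integrable on the end.
\end{itemize}
We say that $X$ \emph{retracts to infinity} if the projection of the end to $\Sigma$ extends to a continuous map $X\to\Sigma$.
\end{definition}

\begin{definition}
The mass of an ALH manifold is
\begin{equation}\label{Eq: mass}
m=\frac1{2n|\Sigma|}\lim_{\rho\to\infty}\int_{\{r=\rho\}}\bigl[N_b(\divv e-\mathrm d\tr e)+(\tr e)\,\mathrm dN_b-e(\nabla N_b,\cdot)\bigr](\nu),
\end{equation}
where $|\Sigma|=\vol(\Sigma,h)$ and all other quantities refer to $b$.
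\end{definition}

Set
$$\mathfrak m(r)=\tfrac12(r^{n+1}-r^{n-1}),\qquad r_c=\sqrt{\frac{n-1}{n+1}},\qquad r_*=\sqrt{\frac{n(n-1)}{(n-2)(n+1)}},\qquad m_*=\mathfrak m(r_*)>0,$$
with $r_*=m_*=\infty$ if $n=2$. The function $\mathfrak m$ increases on $[r_c,\infty)$, and we denote its inverse there by $m\mapsto r_m$. For $m>\mathfrak m(r_c)$, the Kottler metric
$$\frac{\mathrm dr^2}{r^2-1-2mr^{1-n}}+r^2h,\qquad r\geq r_m,$$
has mass $m$, scalar curvature $-n(n+1)$ and an area-minimizing minimal boundary.

\begin{theorem}\label{Thm: main}
Let $(X^{n+1},g)$, $n\geq2$, be ALH and retract to infinity. Assume that $R_g\geq-n(n+1)$, and that $H_{\partial X}\leq0$ for the normal pointing into $X$. Let $\mathcal A$ be the infimum of the areas of closed hypersurfaces separating $\partial X$ from infinity. Then
\begin{equation}\label{Eq: mass bound}
m\geq\mathfrak m(r_c)=-\frac1{n+1}\Bigl(\frac{n-1}{n+1}\Bigr)^{\frac{n-1}2}.
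\end{equation}
If $m<m_*$, in particular if $m\leq0$, then
\begin{equation}\label{Eq: Penrose}
\mathcal A\leq r_m^n|\Sigma|.
\end{equation}
Consequently $\mathcal A\geq|\Sigma|$ implies $m\geq0$.
\end{theorem}

Our sign convention gives the far coordinate hypersurfaces positive mean curvature for the normal pointing to infinity.

\begin{remark}
The Kottler metrics show that \eqref{Eq: mass bound} and \eqref{Eq: Penrose} are sharp. We do not classify the cases of equality. We also do not prove \eqref{Eq: Penrose} for $n\geq3$ and $m\geq m_*$, where the comparison space used below is no longer negatively curved.
\end{remark}

\subsection{Volume comparison}
Schoen \cite{Sch} conjectured that a closed hyperbolic $D$-manifold has least volume among metrics with $R\geq-D(D-1)$. In dimension three this follows from Perelman's work, see \cite{AST}. Under a Ricci bound it is due to Besson, Courtois and Gallot \cite{BCG}. An integral scalar curvature bound for simplicial volume, with a dimensional constant, appears in \cite{OA}. We need a sharp noncompact statement, closely related to the volume-renormalized mass of \cite{DKM}. None of these results is used in its proof.

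\begin{theorem}\label{Thm: volume}
Let $(Y^D,g_Y)$ be a smoothly conformally compact manifold with $\Ric=-(D-1)g_Y$ and sectional curvature at most $-a<0$. Let $(M^D,g)$ be a Riemannian manifold without boundary, and let $K\subset M$ and $K_Y\subset Y$ be compact smooth domains. Suppose that a smooth map $f:M\to Y$ sends $M-K$ isometrically onto $Y-K_Y$. Then
$$\int_K\Bigl(\frac{(R_g)_-}{D(D-1)}\Bigr)^{D/2}\geq\vol(K_Y).$$
\end{theorem}

\subsection{Sketch of the proofs}
Write the differential of a map $F:M\to Y$ as $dF=Ok$, with $O$ an isometry and $k\geq0$. Where $k$ is invertible, the scalar curvature can be expressed through $\nabla O$. Frame identities of this kind are classical, see Nester \cite{Nes} and also \cite{Hir}. For the polar frame, the symmetry of $\nabla dF$ gives the quadratic term a sign. If $F$ is critical for $\int\tr k$, this bounds its Jacobian by the scalar curvature.

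A minimizer of $\int\tr k$ need not be regular enough to have a degree. We therefore add a small Dirichlet term, and let the coefficient of the main term depend on $dF$ so that the resulting error cancels. The same choice forces a Lipschitz bound. To obtain Theorem \ref{Thm: volume} we then show that these maps move no volume through infinity.

For Theorem \ref{Thm: main}, we warp a circle over $X$, in the spirit of \cite{FCS,BHHSZ}, and collapse it along a hypersurface found by a free boundary problem. We compare the result with the Riemannian Kottler metric on $\mathbf R^2\times\Sigma$. As in the Euclidean action of Gibbons and Hawking \cite{GH}, the volume difference becomes a combination of mass and area.

\subsection{Organization of the paper}
Section \ref{Sec: maps} constructs maps with controlled Jacobian. Section \ref{Sec: volume} proves Theorem \ref{Thm: volume}, and Section \ref{Sec: mass} proves Theorem \ref{Thm: main}.

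\section{Maps with controlled Jacobian}\label{Sec: maps}

\subsection{The set-up}
In this section $(M^D,g)$ is closed, $Y$ is as in Theorem \ref{Thm: volume}, and $f_1:M\to Y$ is smooth.

For a linear map $A=Ok$, let $\lambda_1\geq\dots\geq\lambda_D\geq0$ be the eigenvalues of $k$, and put $S(A)=\tr k$ and $\Jac A=\det k$. For a map $F$ we abbreviate $S=S(dF)$ and $\Jac F=\Jac dF$. We call $Q$ \emph{aligned} with $A$ if $Q=Oq$ for some polar decomposition, where $q$ is symmetric, commutes with $k$, and $0\leq q\leq I$. Then $AQ^T\geq0$, so
\begin{equation}\label{Eq: aligned}
\ip Q{HA}\geq c\ip QA\quad\text{for every symmetric }H\geq cI.
\end{equation}

All our maps have the form $F=\exp_{f_1}\xi$. Distances, geodesics and parallel transport between their values are taken in the universal cover of $Y$. Let $\Phi_F=-\exp_F^{-1}f_1$ be the gradient of $\frac12d(\cdot,f_1)^2$ at $F$. Comparison geometry gives
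\begin{equation}\label{Eq: Hessian}
\nabla\Phi_F=H\,dF-B\,df_1,\qquad I\leq H\leq C(1+d(F,f_1))I,\qquad\|B\|\leq1.
\end{equation}
Hence, for $Q$ aligned with $dF$,
\begin{equation}\label{Eq: force}
\ip Q{\nabla\Phi_F}\geq\ip Q{dF}-S(df_1).
\end{equation}

Along a geodesic homotopy, the differentials $A_t$ satisfy $A_t''=P_tA_t$ in a parallel frame, with $P_t\geq0$ symmetric. By \eqref{Eq: aligned}, $t\mapsto\ip Q{A_t}$ has nonnegative second derivative at $t_0$ if $Q$ is aligned with $A_{t_0}$. Thus a convex function of $A$ with aligned subgradients, such as $S$, is convex along geodesic homotopies.

\begin{proposition}\label{Prop: maps}
Let $\mu>0$, and let $J>0$ be a smooth function such that
\begin{equation}\label{Eq: J}
R_g+D(D-1)J^{2/D}+2\mu\bigl(DJ^{1/D}-S(df_1)\bigr)>0\quad\text{on }M.
\end{equation}
Then there are Lipschitz maps $F_j$, fields $Q_j$ aligned with $dF_j$, and numbers $\mu_j\to\mu$ such that
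\begin{itemize}
\item[(i)] $\divv Q_j=\mu_j\Phi_{F_j}$ weakly;
\item[(ii)] $\int S(dF_j)$ is bounded, and $\ip{Q_j}{dF_j}\geq\frac1{2D}S(dF_j)-1$;
\item[(iii)] the defect $\mathfrak d_j=S(dF_j)-\ip{Q_j}{dF_j}$ tends to zero in $L^1$;
\item[(iv)] $\int(\Jac F_j-J)_+\to0$.
\end{itemize}
\end{proposition}

\subsection{Identities for the polar frame}
Let $F$ be smooth with $dF=Ok$ invertible. At a given point choose an orthonormal eigenbasis $e_i$ of $k$. Let $K_{ij}$ be the sectional curvature of the plane spanned by $Oe_i$ and $Oe_j$. Write $\Delta F=\divv dF$, and define
$$\omega_{i,jl}=\ip{(\nabla_iO)e_j}{Oe_l},\qquad W=O^T\divv O,\qquad U=O^T\Delta F-\nabla S,\qquad\mathcal K=-\sum_{i\neq j}K_{ij}\lambda_i\lambda_j.$$
The weights $-K_{ij}$ are nonnegative with row sums $D-1$. The weighted arithmetic-geometric mean inequality therefore gives
\begin{equation}\label{Eq: AMGM}
\mathcal K\geq D(D-1)(\Jac F)^{2/D}.
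\end{equation}
For $\eps>0$ put $E=\eps(k+\eps)^{-1}$, with eigenvalues $E_i$, and $\chi=\log\det(I+k/\eps)$.

\begin{lemma}\label{Lem: polar}
With $\varrho_l=E_l\sum_jE_j\omega_{j,jl}$, we have
\begin{align}
\divv W&\leq\tfrac12\bigl(|W|^2-R_g-\mathcal K\bigr),\label{Eq: div W}\\
\divv U&\leq\ip{\nabla S+U}W-\ip{\Ric_g}k,\label{Eq: div U}\\
O^T\divv(OE)&=-E\nabla\chi+\varrho.\label{Eq: div E}
\end{align}
\end{lemma}

\begin{proof}
The coefficient $\omega_{i,jl}$ is skew in $j,l$, and the symmetry of $\nabla dF$ reads
\begin{equation}\label{Eq: closed}
(\nabla_ik)_{jl}+\lambda_j\omega_{i,jl}=(\nabla_jk)_{il}+\lambda_i\omega_{j,il}.
\end{equation}
For $F^*TY$-valued one-forms $\alpha,\beta$, the Ricci identity gives, with summation over $i,j$,
\begin{multline}\label{Eq: Ricci identity}
\nabla_j\bigl(\ip{\alpha_i}{\nabla_i\beta_j}-\ip{\alpha_j}{\divv\beta}\bigr)
=\ip{\nabla_j\alpha_i}{\nabla_i\beta_j}-\ip{\divv\alpha}{\divv\beta}\\
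+\Ric_{ij}\ip{\alpha_i}{\beta_j}+\ip{\alpha_i}{\Rm^Y(dFe_j,dFe_i)\beta_j}.
\end{multline}
For $\alpha=\beta=O$ this is
$$-2\divv W=G-|W|^2+R_g+\mathcal K,\qquad G=\sum_{i,j,l}\omega_{i,jl}\omega_{j,il}.$$
We claim that $G\geq0$. Terms with $l\in\{i,j\}$ vanish, and terms with $i=j$ are squares. Three distinct indices, say $1,2,3$, contribute $-2(xy+yz+zx)$, where $x=\omega_{1,23}$, $y=\omega_{2,31}$ and $z=\omega_{3,12}$. The cyclic sum of \eqref{Eq: closed} is
$$\lambda_1(y+z)+\lambda_2(z+x)+\lambda_3(x+y)=0.$$
So two of the three brackets have nonpositive product, say $(x+y)(x+z)\leq0$. Then $xy+yz+zx\leq-x^2\leq0$. This proves the claim and \eqref{Eq: div W}.

For $\alpha=O$ and $\beta=dF$, the left side of \eqref{Eq: Ricci identity} is $-\divv U$. The first term on the right is $\ip{\nabla O}{\nabla dF}$, which is nonnegative because $O$ is the gradient of the convex function $S$. The last term is $-\sum_{i\neq j}K_{ij}\lambda_i\lambda_j^2\geq0$. This gives \eqref{Eq: div U}.

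Finally, \eqref{Eq: closed} implies $(\nabla_jk)_{jl}=(\nabla_lk)_{jj}+\lambda_l\omega_{j,jl}$. Since $\nabla E=-\eps^{-1}E(\nabla k)E$ and $E_l\lambda_l=\eps(1-E_l)$, we get
$$(\divv E)_l=-E_l\nabla_l\chi-(1-E_l)\sum_jE_j\omega_{j,jl}.$$
Adding $\sum_jE_j\omega_{j,jl}$ yields \eqref{Eq: div E}.
\end{proof}

\subsection{A regularization with Lipschitz solutions}
For $0<\eps\leq1$ let
$$S_\eps=S-\eps\chi=\sum_i\bigl(\lambda_i-\eps\log(1+\lambda_i/\eps)\bigr).$$
This is a convex $C^2$ function of $A$, with aligned gradient $O_\eps=O(I-E)$. Put $o_i=\lambda_i/(\lambda_i+\eps)$. In singular frames its Hessian on a matrix $T$ is
$$\sum_i\frac{\eps T_{ii}^2}{(\lambda_i+\eps)^2}+\frac12\sum_{i<j}\Bigl[\frac{\eps(T_{ij}+T_{ji})^2}{(\lambda_i+\eps)(\lambda_j+\eps)}+\frac{o_i+o_j}{\lambda_i+\lambda_j}(T_{ij}-T_{ji})^2\Bigr].$$
In particular the Hessian is bounded, and $\mathcal D=\ip{\nabla O_\eps}{\nabla dF}$ satisfies
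\begin{equation}\label{Eq: D}
\eps|\nabla\chi|^2+\frac{\eps|\nabla dF|^2}{(1+|dF|)^2}\leq C(D)\,\mathcal D.
\end{equation}
Given $\delta>0$ and $\Lambda\geq4$ with $\delta\eps\log\Lambda\leq1$, define
$$\vartheta(v)=1-\frac1v+\delta\eps\log\min\{v,\Lambda\},\qquad v\geq1.$$
This function is strictly increasing, with values in $[0,2)$.

\begin{lemma}\label{Lem: existence}
For all small $\delta$ there are a Lipschitz map $F\in W^{2,2}$ and a function $v\geq1$ with
\begin{equation}\label{Eq: system}
\divv\bigl(v^{-1}O_\eps+\delta\,dF\bigr)=\mu\Phi_F,\qquad\vartheta(v)=\delta S_\eps(dF).
\end{equation}
Moreover $S\leq C/\delta$, and
\begin{gather}
\int v(1+S)+\delta\int\lambda_1^2(\lambda_2-\eps)_+\leq C,\label{Eq: est 1}\\
\eps\int\bigl(|\nabla dF|^2+v|\nabla\chi|^2+v|\nabla\log\min\{v,\Lambda\}|^2\bigr)\leq C_\delta.\label{Eq: est 2}
\end{gather}
The constants do not depend on $\eps$ or $\Lambda$, and $C$ does not depend on $\delta$.
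\end{lemma}

\begin{proof}
\emph{Step 1: an approximate system.} For $\alpha>0$ we replace the second equation by
\begin{equation}\label{Eq: v}
-\alpha\Delta v+\alpha(v-1)+\vartheta(v)=\min\{\delta S_\eps(dF),3\}.
\end{equation}
Given $F$, this has a unique solution, which is bounded in $W^{2,p}$ for every $p<\infty$. The maximum principle gives $v\geq1$ and $\alpha(v-1)+\vartheta(v)\leq3$.

Given $v\geq1$ in $C^1$, the functional
$$\int v^{-1}S_\eps(dF)+\frac\delta2|dF|^2+\frac\mu2d(F,f_1)^2$$
is coercive and strictly convex along geodesic homotopies. Let $F$ be its unique minimizer. Locally, its distance $w$ from a fixed point satisfies $\divv(\delta\nabla w+\text{a bounded field})\geq-C$, so $F$ is bounded.

Let $F'$ be the harmonic replacement of $F$ on a small ball $B_\rho$. Comparing $F'$ with the midpoint map, and then $F$ with $F'$, gives
$$\int_{B_\rho}(|dF|-|dF'|)^2\leq2\int_{B_\rho}\bigl(|dF|^2-|dF'|^2\bigr)\leq C_\delta\int_{B_\rho}(1+|dF'|).$$
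The interior gradient estimate for $F'$ \cite{ES} and Morrey iteration now show that $F$ is H\"older continuous, uniformly in $v$. In charts, $F$ is a continuous weak solution of a strongly elliptic system with natural growth. Difference quotients then give $F\in W^{2,2}\cap W^{1,4}$; see \cite[Chapter II]{Gia}.

If $v_i\to v$ uniformly, then uniqueness and convergence of the energies show that the minimizers converge strongly in $W^{1,2}$. The Schauder fixed point theorem in $C^1$ thus provides a pair $(F,v)$ solving \eqref{Eq: v} and the first equation of \eqref{Eq: system}.

\emph{Step 2: the estimate.} Multiply the first equation by $\divv(vO_\eps)$ and integrate. Since $\|O_\eps\|\leq1$,
$$\ip{\divv(v^{-1}O_\eps)}{\divv(vO_\eps)}=|\divv O_\eps|^2-|O_\eps\nabla\log v|^2\geq-|\nabla\log v|^2.$$
The integral of \eqref{Eq: Ricci identity} for the pair $(vO_\eps,dF)$, valid by approximation, gives
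$$\int\ip{\Delta F}{\divv(vO_\eps)}\geq\int v\bigl(\mathcal D+a\lambda_1^2(\lambda_2-\eps)_+-CS\bigr)+\int\ip{\nabla v}{\nabla S_\eps}.$$
We have $-\Delta v\geq0$ where $\delta S_\eps\geq3$. Hence \eqref{Eq: v} implies
$$\delta\int\ip{\nabla v}{\nabla S_\eps}\geq\int(-\Delta v)\min\{\delta S_\eps,3\}\geq\int|\nabla\log v|^2+\delta\eps\int_{\{v<\Lambda\}}\frac{|\nabla v|^2}v.$$
The two terms $|\nabla\log v|^2$ cancel. The right side of the equation contributes $-\mu\int v\ip{O_\eps}{\nabla\Phi_F}$, which we estimate by \eqref{Eq: force} and $\ip{O_\eps}{dF}\geq S-D\eps$. For small $\delta$ we arrive at
$$\delta\int v\bigl(\mathcal D+a\lambda_1^2(\lambda_2-\eps)_+\bigr)+\delta\eps\int_{\{v<\Lambda\}}\frac{|\nabla v|^2}v+\frac\mu2\int vS\leq C\int v.$$
Testing \eqref{Eq: v} with $v$ gives $\int(v-1)\leq\delta\int vS$. So both sides are bounded by a constant $C$ when $\delta$ is small.

\emph{Step 3: the limit $\alpha\to0$.} Along a subsequence, $F_\alpha\to F$ uniformly and weakly in $W^{1,2}$. By \eqref{Eq: D}, the fields $dF_\alpha/\sqrt{1+|dF_\alpha|^2}$ are bounded in $W^{1,2}$. We may therefore assume that $dF_\alpha\to dF$ almost everywhere.

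Since $\alpha v_\alpha\to0$ in $L^1$, the functions $\vartheta(v_\alpha)$ converge weakly to $\min\{\delta S_\eps(dF),3\}$. Testing \eqref{Eq: v} with $\vartheta(v_\alpha)$ gives
$$\int\vartheta(v_\alpha)^2\leq\int\vartheta(v_\alpha)\min\{\delta S_\eps(dF_\alpha),3\},$$
so the convergence is strong. Thus a subsequence of $v_\alpha$ converges almost everywhere, and its limit $v$ is finite by Fatou's lemma.

As $\vartheta<2$, the truncation disappears in the limit, and we obtain \eqref{Eq: system} with $S\leq C/\delta$. The bounds \eqref{Eq: est 1} and \eqref{Eq: est 2} follow from Step 2, \eqref{Eq: D} and lower semicontinuity.
\end{proof}

\subsection{The Jacobian bound}
\begin{proof}[Proof of Proposition \ref{Prop: maps}]
We take $\delta$ small, then $\Lambda$ large, and then $\eps$ small. Here $o(1)$ refers to $\eps\to0$ with $\delta$ and $\Lambda$ fixed. Put
$$p=1/v,\qquad Q=pO_\eps+\delta\,dF,\qquad\sigma=\chi+\log\min\{v,\Lambda\}.$$
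The second equation of \eqref{Eq: system} says that
\begin{equation}\label{Eq: p}
p+\delta S=1+\delta\eps\sigma,\qquad0\leq\eps\sigma=o(1).
\end{equation}
So $Q$ is aligned with $dF$ after division by a constant $1+o(1)$. This gives (i). Also
$$\ip Q{dF}\geq pS+\delta|dF|^2-D\eps\geq\max\Bigl\{\frac SD,\ S-\delta\sum_{i\neq j}\lambda_i\lambda_j\Bigr\}-D\eps,$$
which gives (ii). Splitting $M$ at $\lambda_1=\delta^{-1/3}$ and using \eqref{Eq: est 1}, we find $\delta\int\lambda_1\lambda_2\leq C\delta^{1/3}+o(1)$. This gives (iii).

To prove (iv), we first compute formally where $dF$ is invertible and $v<\Lambda$. By \eqref{Eq: div E} and \eqref{Eq: p}, the equation is
$$\mu O^T\Phi_F=pW+\delta U-p\varrho+P\nabla\sigma,\qquad P=\delta\eps I+pE>0.$$
The divergence of the left side is $\ip W{\mu O^T\Phi_F}+\mu\ip O{\nabla\Phi_F}$. On the other hand, \eqref{Eq: div W}, \eqref{Eq: div U} and \eqref{Eq: p} give
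$$\divv(pW+\delta U)\leq\ip{\delta\eps\nabla\sigma+\delta U}W+\frac p2\bigl(|W|^2-R_g-\mathcal K\bigr)+C\delta S.$$
After subtracting, the terms containing $W$ are $\frac p2|W|^2+p\ip{E\nabla\sigma-\varrho}W$. Completing the square and using \eqref{Eq: force}, we obtain
\begin{equation}\label{Eq: key}
\begin{gathered}
\divv(P\nabla\sigma-p\varrho)\geq\Psi-\tfrac12|E\nabla\sigma-\varrho|^2,\\
\Psi=\frac p2(R_g+\mathcal K)+\mu\bigl(S-S(df_1)\bigr)-C\delta S.
\end{gathered}
\end{equation}

Fix $\gamma>0$ such that \eqref{Eq: J} still holds for $e^{-2\gamma}J$. Consider the test function
$$\zeta=\zeta_1\bigl(\sigma-\log(\eps^{-D}J)\bigr)\,\zeta_2(v/\Lambda).$$
Here $\zeta_1$ increases smoothly from $0$ on $(-\infty,-\gamma]$ to $1$ on $[0,\infty)$, and $\zeta_2$ decreases smoothly from $1$ on $[0,\frac12]$ to $0$ on $[1,\infty)$. On $\{\zeta>0\}$ we have
\begin{equation}\label{Eq: support}
\det(k+\eps)\geq e^{-\gamma}pJ.
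\end{equation}
Since $S\leq C/\delta$, it follows for small $\eps$ that $\lambda_D\geq c_\delta p\geq c_\delta/\Lambda$ and $P\leq C_\delta\eps I$ on this set.

We may test \eqref{Eq: key} with $\zeta$. Indeed, \eqref{Eq: div E} holds almost everywhere on $\{\zeta>0\}$ by the chain rule. For \eqref{Eq: div W} and \eqref{Eq: div U}, approximate $F$ in $W^{2,2}$ by smooth, uniformly Lipschitz maps $F^i$. Test the inequalities for $F^i$ with $\zeta p\,\phi(dF^i)$ and $\zeta\phi(dF^i)$ respectively, where $\phi\geq0$ is a smooth cut-off supported in the invertible matrices and equal to $1$ for $\lambda_D\geq c_\delta/2\Lambda$. Each term is at most quadratic in $\nabla dF^i$, with bounded continuous coefficients, and so passes to the limit.

For small $\delta$ and $\eps$, we have $\Psi\geq c_0>0$ on $\{\zeta>0\}$. If $S$ exceeds a large fixed constant, this follows from the term $\mu S$. Otherwise $p\geq1-C\delta$, and \eqref{Eq: support} gives $\Jac F\geq e^{-2\gamma}J$. We then use \eqref{Eq: AMGM}, $S\geq D(\Jac F)^{1/D}$ and the choice of $\gamma$.

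On $\{\zeta>0\}$ we also have $|E|\leq C_{\delta,\Lambda}\eps$ and $|\varrho|\leq C_{\delta,\Lambda}\eps^2|\nabla dF|$. By \eqref{Eq: est 2}, the terms containing $\varrho$, $|E\nabla\sigma|^2$ or $\nabla J$ contribute $o(1)$. The remaining term with $\zeta_1'$ has a favorable sign, because $P>0$. Therefore
$$c_0\int\zeta\leq C_\delta\,\eps\int_{\{\Lambda/2<v<\Lambda\}}|\nabla\sigma||\nabla\log v|+o(1)\leq\frac{C_\delta}\Lambda+o(1).$$
Now $\zeta=1$ on $\{\Jac F>J,\ v\leq\Lambda/2\}$, and $\vol\{v>\Lambda/2\}\leq C/\Lambda$. As $\Jac F\leq C_\delta$, we conclude that
$$\int(\Jac F-J)_+\leq C_\delta/\Lambda+o(1).$$
A diagonal sequence satisfies (i)--(iv).
\end{proof}

\section{Volume comparison}\label{Sec: volume}

\subsection{Reduction to a closed manifold}
Assume the hypotheses of Theorem \ref{Thm: volume}. Near infinity write $g_Y=\mathrm ds^2+g_s$, and identify the ends of $M$ and $Y$ by $f$. Let $M_T$ be the compact region bounded by $\{s=T\}$.

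Join two copies of $M_T$ by a collar with coordinate $t\in[T,T+3]$ and metric $\mathrm dt^2+g_{s(t)}$. We choose $s(t)$ smooth, symmetric about the midpoint, equal to $t$ near $T$, nondecreasing on $[T,T+1]$ and constant on $[T+1,T+2]$. This gives a closed manifold $M'$. The map $f$ extends to $M'$ by $(t,z)\mapsto(s(t),z)$ on the collar.

Let $K'$ be a fixed compact neighborhood of the two copies of $K$. Choose a smooth field $O_0$ along $f$ with $\|O_0\|\leq1$ as follows. Outside $K'$ and the collar it equals $df$. On the collar it equals $\operatorname{diag}(o(t),I)$, where $o$ passes from $1$ to $-1$ within $[T+1,T+2]$. Then
\begin{equation}\label{Eq: calibration}
\ip{O_0}{df}=S(df)\quad\text{outside }K'.
\end{equation}
Fix $\mu>0$. Put $f_1=\exp_f(-\mu^{-1}\divv O_0)$ on the collar and $f_1=f$ elsewhere. Thus $\mu\Phi_f=\divv O_0$ outside $K'$.

Let $F_j,Q_j$ be given by Proposition \ref{Prop: maps}, for any $J$ satisfying \eqref{Eq: J}. We drop the index $j$, and $o(1)$ now refers to $j\to\infty$. Write $F=\exp_f\xi$, and let $\Xi$ be the velocity at $F$ of the geodesic $\exp_f(t\xi)$.

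\subsection{Estimates for the displacement}
\begin{lemma}\label{Lem: displacement}
There is $C_0$, independent of $T$ and $J$, such that for large $j$
$$\int_{M'}|\xi|^2\leq C_0\qquad\text{and}\qquad\sup_{M_{T-2}}|\xi|\leq C_0.$$
\end{lemma}

\begin{proof}
We first show that a local $L^2$ bound implies a local sup bound. On a small ball $B$ centered at $x_0$, let $w=d(F,f_1(x_0))$. For $l\geq1+\sup_Bd(f_1,f_1(x_0))$, test the equation with $\psi(w-l)_+\nabla d(\cdot,f_1(x_0))$, where $\psi$ is a cut-off function. The term containing $\Phi_F$ is nonnegative. Hessian comparison, \eqref{Eq: aligned} and (ii) give
$$\int\psi\min\{(w-l)_+,1\}\,S\leq C\int(\psi+|\nabla\psi|)(w-l)_+.$$
Since $|\nabla w|\leq S$, for $l<l'\leq l+1$ we get
$$\int\psi|\nabla(w-l')_+|\leq\frac C{l'-l}\int(\psi+|\nabla\psi|)(w-l)_+.$$
Let $y_i$ be the integral of $(w-l-1+2^{-i})_+$ over $\frac12(1+2^{-i})B$. The $W^{1,1}$ Sobolev inequality yields $y_{i+1}\leq C^{i+1}y_i^{1+1/D}$. Since $y_0\leq l^{-1}\int_Bw^2$, De Giorgi iteration gives
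\begin{equation}\label{Eq: sup}
\sup_{\frac12B}w\leq C\Bigl(1+\int_Bw^2\Bigr).
\end{equation}
On $M_{T-1}$ the radius and the constant can be chosen independently of $T$.

Testing the equation with $\Phi_F$ and using \eqref{Eq: force} bounds $\int d(F,f_1)^2$. Hence $|\xi|\leq C_T$ on $M'$. By \eqref{Eq: sup}, it remains to make the $L^2$ bound uniform in $T$.

Let $A_t$ be the differential of $\exp_f(t\xi)$, so that $A_0'=\nabla\xi$ and $A_1'=\nabla\Xi$. Convexity of the squared distance gives $\ip{\Phi_F}\Xi\geq\ip{\Phi_f}\xi+|\xi|^2$. Testing the equation with $\Xi$ therefore gives
\begin{equation}\label{Eq: monotone}
\mu_j\int|\xi|^2\leq\int\bigl(\ip{O_0}{A_0'}-\ip Q{A_1'}\bigr)+C\int_{K'}|\xi|+o(1).
\end{equation}
On $K'$ the first integrand is at most $\mathfrak d+C(1+|\xi|)$, by \eqref{Eq: Hessian} applied at both ends of the geodesic.

Outside $K'$ we use the convexity of $\varphi(t)=S(A_t)$. By \eqref{Eq: calibration}, $\ip{O_0}{A_0'}\leq\varphi'(0^+)$. For $0<\gamma<1$,
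$$\ip Q{A_1-A_{1-\gamma}}\geq\varphi(1)-\mathfrak d-\varphi(1-\gamma)\geq\gamma\varphi'(0^+)-\mathfrak d.$$
As $|A_t''|\leq C_T(1+S)$, the integrand is at most $\mathfrak d/\gamma+C_T\gamma(1+S)$ there. Let $j\to\infty$ and then $\gamma\to0$, using (ii) and (iii). Only the integrals over $K'$ remain in \eqref{Eq: monotone}, and the uniform bound follows.
\end{proof}

For large $T$, Lemma \ref{Lem: displacement} provides $s_0\in[T/4,T/2]$ such that, along a subsequence,
\begin{equation}\label{Eq: shell}
\int_{\{|s-s_0|\leq C_0+5\}}|\xi|^2\leq C/T.
\end{equation}
From now on we work in the first copy of $M_T$, and $C$ is independent of $T$ and $J$. Let $\eta:Y\to[0,1]$ equal $1$ inside $\{s=s_0\}$ and $0$ outside $\{s=s_0+1\}$, with bounded derivatives.

\begin{lemma}\label{Lem: flux}
We have $\bigl|\int_{M_{T-2}}(\eta\circ F-\eta\circ f)\bigr|\leq C/T+o(1)$.
\end{lemma}

\begin{proof}
Put $Z=\nabla\eta$. By Taylor's formula and \eqref{Eq: shell}, it suffices to bound $\int\ip Z\xi$.

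On the shell, $f=f_1$ is the identity. We transport vectors from $F(x)$ back to $x$, so that $A=dF=Ok$ and $Q=Oq$ are endomorphisms. Set $\mathfrak e=|\xi|^2(1+S)$. The Jacobi equation gives
$$A_t=I+t\nabla\xi+O(\mathfrak e),\qquad\nabla\Xi=A-I+O(\mathfrak e).$$
Test the equation with $\psi|\xi|^2\Xi$, where $\psi$ is a cut-off function on the shell. By \eqref{Eq: aligned} and (ii), $\int\mathfrak e\leq C/T$ on $\{|s-s_0|\leq4\}$.

Next test with $\psi^2\Xi$, for $\psi$ supported in this smaller shell, and subtract $\int\divv(\psi^2\xi)=0$. We get
$$\int\psi^2\ip{Q-I}{A-I}\leq C/T+C\int\psi|Q-I||\xi|.$$
Now $\ip{Q-I}{A-I}=(S-\tr A)+\tr(I-Q)-\mathfrak d$, and $|Q-I|^2\leq2\tr(I-Q)$. So the nonnegative function
$$\mathcal E=\mathfrak e+\mathfrak d+(S-\tr A)+\tr(I-Q)$$
has integral at most $C/T+o(1)$ on the support of $Z$. From $S-\tr A=\frac12|(O-I)\sqrt k|^2$ we also obtain
\begin{equation}\label{Eq: quadratic}
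|\xi|\bigl(|Q-I|+|(Q-I)A^T|+|A-A^T|\bigr)\leq C\mathcal E.
\end{equation}

Finally, test the equation with the parallel transport of $Z(x)$ to $F(x)$. Its derivative in the direction $e_i$ is
$$\nabla_iZ+\Rm\bigl(\xi,e_i+\tfrac12\nabla_i\xi\bigr)Z+O(\mathfrak e).$$
In the pairing with $Qe_i$ we may replace $Q$ by $I$, at the cost of $O(\mathcal E)$. For the first term this holds because $\nabla Z$ is symmetric and the symmetric part of $I-Q$ is nonnegative. For the second it follows from \eqref{Eq: quadratic}. Using $\Ric=-(D-1)g$, we find
$$(D-1+\mu_j)\int\ip Z\xi=-\frac12\int\sum_i\ip{\Rm(\xi,\nabla_i\xi)Z}{e_i}+O(1/T)+o(1).$$
The integrand on the right is a linear combination of the expressions
$$\xi_a\nabla_i\xi_b-\xi_b\nabla_i\xi_a=\nabla_b(\xi_a\xi_i)-\nabla_a(\xi_b\xi_i)+O\bigl(|\xi||\nabla\xi-(\nabla\xi)^T|\bigr).$$
Integration by parts and \eqref{Eq: quadratic} show that its integral is $O(1/T)+o(1)$.
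\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: volume}]
Let $L=\max_KS(df)$. On $M_T$ define
$$J_\mu=\Bigl(\frac{(R_g)_-+2\mu L}{D(D-1)}\Bigr)^{D/2}\text{ on }K,\qquad J_\mu=1\text{ elsewhere}.$$
This function is upper semicontinuous, and every $J>J_\mu$ satisfies \eqref{Eq: J} on $M_T$. So we can choose $J$ satisfying \eqref{Eq: J} on $M'$ with $\int_{M_{T-2}}|J-J_\mu|\leq1/T$.

The map $f:M\to Y$ has degree one mod $2$, and $|\xi|\leq C_0$ on $M_{T-2}$. For large $T$, the image $F(M_{T-2})$ therefore contains the support of $\eta$, and $\eta\circ F=\eta\circ f=1$ on $K$. The area formula, (iv) and Lemma \ref{Lem: flux} give
$$\int_Y\eta\leq\int_{M_{T-2}}(\eta\circ F)\Jac F\leq\int_{M_{T-2}}(\eta\circ f)J_\mu+C/T+o(1).$$
The integrals outside $K_Y$ and $K$ cancel, so $\vol(K_Y)\leq\int_KJ_\mu+C/T$. Let $T\to\infty$ and then $\mu\to0$.
\end{proof}

\section{Circle warping and the mass}\label{Sec: mass}

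Let $(X,g)$ be as in Theorem \ref{Thm: main}. We may assume $\tau\leq n+1$. Set $D=n+2$.

\subsection{The comparison space}
Fix $r_0\in(r_c,r_*)$, and put
$$m_0=\mathfrak m(r_0),\quad V=r^2-1-2m_0r^{1-n},\quad N_0=\sqrt V,\quad g_0=\frac{\mathrm dr^2}V+r^2h,\quad\kappa=\tfrac12V'(r_0)>0.$$
Give $\theta$ the period $2\pi/\kappa$. Then $g_Y=g_0+N_0^2\mathrm d\theta^2$ is a smooth conformally compact metric on $Y=\mathbf R^2\times\Sigma$ with $\Ric=-(n+1)g_Y$, and $\Delta_{g_0}N_0=(n+1)N_0$. The sectional curvatures of $g_Y$ are convex combinations of
$$-\frac{V''}2=-1+\frac{n(n-1)m_0}{r^{n+1}},\qquad-\frac{V'}{2r}=-1-\frac{(n-1)m_0}{r^{n+1}},\qquad\frac{\sec_h-V}{r^2}.$$
On $[r_0,\infty)$, the first is negative because $r_0<r_*$, the second because $r_0>r_c$, and the third because $\sec_h<0$. All three tend to $-1$. So Theorem \ref{Thm: volume} applies to $Y$.

\subsection{Extension across the boundary}
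Let $X'$ be the compact part of $X$ bounded by $\partial X$ and a far coordinate hypersurface. Its boundary is weakly mean-convex for the outward normal. Attach to $X$ along $\partial X$ an infinite chain of copies of $X'$, each the reflection of the preceding one. The resulting manifold $\widehat X$ has a periodic end and a $1$-Lipschitz folding map onto $X$.

Miao's smoothing \cite[Section 3]{Miao} applies to each of the mean-convex corners. It changes the metric only in a collar of width $\ell$, keeps the scalar curvature bounded below independently of $\ell$, and converges uniformly as $\ell\to0$. We apply it periodically and still write $g$ for the smooth metric.

A closed hypersurface separating the two ends of $\widehat X$ folds onto a mod $2$ cycle homologous to $\partial X$. Such a cycle bounds a set of finite perimeter together with $\partial X$, so its mass is at least $\mathcal A$. Thus every separating hypersurface has area at least $\mathcal A_\ell$, where $\mathcal A_\ell\to\mathcal A$ as $\ell\to0$.

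\subsection{The warping function}
We use a smooth approximation of the one-phase free boundary problem of \cite{AC}.

\begin{lemma}\label{Lem: lapse}
Fix $0<\kappa_1<\kappa$ and a small $\ell$. For small $\eps$ there are a domain $\Omega\subset\widehat X$, which is the union of the ALH end and a bounded set, and a smooth function $N>0$ on $\Omega$ with the following properties.
\begin{itemize}
\item[(a)] The boundary $\Gamma=\partial\Omega$ is smooth, and $N=0$ and $0<|\nabla N|<\kappa$ on $\Gamma$.
\item[(b)] $\liminf_{\eps\to0}\int_\Gamma|\nabla N|\geq\kappa_1\mathcal A_\ell$.
\item[(c)] $N-N_0=O(r^{1-\tau})$ with two derivatives, and $\int_\Omega|\Delta N-(n+1)N|\leq C\eps$.
\item[(d)] The metric $\tilde g=g+N^2\mathrm d\theta^2$ on $\Omega\times\mathbf S^1$ satisfies
$$\int\Bigl[\Bigl(\frac{(R_{\tilde g})_-}{D(D-1)}\Bigr)^{D/2}-1\Bigr]_+\leq C(\ell+\eps).$$
\end{itemize}
Here $C$ does not depend on $\ell$ or $\eps$.
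\end{lemma}

\begin{proof}
Choose a smooth function $\beta\geq0$ such that
\begin{itemize}
\item $\beta=0$ on $(-\infty,-3\eps]\cup[-2\eps,-\eps]$;
\item $\beta>0$ on $(-3\eps,-2\eps)$, with integral $\kappa_1^2/2$ there;
\item $\beta$ is convex on $[-2\eps,\infty)$, and $\beta(t)=(n+1)t$ for $t\geq\eps$.
\end{itemize}
Put $\mathcal B(t)=\int_{-3\eps}^t\beta$. We solve $\Delta u=\beta(u)$ on $\widehat X$.

\emph{Barriers.} Far out, $(\Delta-n-1)N_0=O(r^{1-\tau})$ and $(\Delta-n-1)r^{1-\tau}\leq-cr^{1-\tau}$. Since $\beta(t)\geq(n+1)t$, there is a positive supersolution
$$u^+=\psi_0N_0+C_1\min\{r^{1-\tau},c_1\},$$
where $\psi_0$ is a cut-off function equal to $1$ far out. We extend $u^+$ by a constant away from the ALH end.

For large $C_2$, the function $w=N_0-C_2r^{1-\tau}$ satisfies $\Delta w>(n+1)w$ on the far end, and $|\nabla w|\geq2\kappa_1$ near its zero set. Let $\phi(t)=t$ for $t\geq\eps$. Continue $\phi$ backwards by
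$$4\kappa_1^2\phi''=\beta(\phi)-(n+1)\phi_+$$
until it reaches $-3\eps$. Then $\frac12\leq\phi'\leq1$ for small $\eps$. The function $u^-=\phi(w)$, extended by $-3\eps$, is a subsolution below $u^+$.

\emph{The solution.} Minimize $\int\frac12|\nabla u|^2+\mathcal B(u)$ between $u^-$ and $u^+$ on an exhaustion, with boundary values $u^-$, and pass to a limit. The limit solves the equation. Schauder estimates give $u-N_0=O(r^{1-\tau})$ with two derivatives.

Fix $r_2$ with $w\geq2$ on $\{r\geq r_2-1\}$, and let $X_0=\widehat X-\{r>r_2\}$. The minimizers are subharmonic and locally bounded, so their energy is locally bounded. Comparing them with competitors cut off to $-3\eps$ on the periodic end gives $\int_{X_0}\mathcal B(u)\leq C$. It follows that
\begin{equation}\label{Eq: volume Omega}
\vol\bigl(X_0\cap\{u>-2\eps\}\bigr)\leq C,
\end{equation}
and that $u\to-3\eps$ and $\nabla u\to0$ along the periodic end.

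\emph{The gradient estimate.} We follow Modica's argument \cite{Mod}. Let $u_1=\sup_{X_0}u^+$, and define $\mathcal G$ by $\mathcal G'(t)=C_3(u_1-t)$ and $\mathcal G(-3\eps)=0$. Consider
$$\mathcal P=|\nabla u|^2-2\mathcal B(u)-2\mathcal G(u)\quad\text{on }X_0.$$
Choose $C_3$, independently of $\eps$, so that $\Ric>-C_3g$ and $\mathcal P\leq0$ on $\{r=r_2\}$. At a positive maximum of $\mathcal P$ we would have $\nabla u\neq0$ and $|\nabla^2u|\geq\beta+\mathcal G'$. The Bochner formula would then give
$$0\geq\tfrac12\Delta\mathcal P\geq(\beta+\mathcal G')\mathcal G'+C_3|\nabla u|^2+\Ric(\nabla u,\nabla u)>0.$$
So $\mathcal P\leq0$, and $|\nabla u|^2\leq2\mathcal B(u)+C_\ell\eps$ on $\{u\leq0\}$.

\emph{Conclusion.} Take a regular value $t_0\in(-2\eps,-\eps)$. Put $\Omega=\{u>t_0\}$ and $N=u-t_0\psi$, where $\psi$ is a cut-off function equal to $1$ on $X_0$ and to $0$ for $r\geq r_2+1$. The gradient estimate gives (a). The regular level sets of $u$ between $-3\eps$ and $-2\eps$ separate the ends. By the divergence theorem and the coarea formula,
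$$\int_\Gamma|\nabla N|=\int_{\{u<t_0\}}\beta(u)\geq\mathcal A_\ell\int_{-3\eps}^{-2\eps}\frac{\beta\,\mathrm dt}{\sqrt{2\mathcal B+C_\ell\eps}}\longrightarrow\kappa_1\mathcal A_\ell.$$
This is (b), and (c) follows from \eqref{Eq: volume Omega}.

For (d), recall that $R_{\tilde g}=R_g-2\Delta N/N$. We have $\Delta N\leq(n+1)N$, except for an error $O(\eps)$ on $\{r_2\leq r\leq r_2+1\}$, where $N\geq1$. So only the smoothing collars remain, and there $R_{\tilde g}\geq-C$. The function $u_+$ is subharmonic, and Moser's sup estimate is uniform in $\ell$. Hence the integral of $u_+$ over the collars is at most $C\ell\int_{X_0}u_+\leq C\ell$. As $N\leq u_++2\eps$, this proves (d).
\end{proof}

\subsection{Collapsing the circle}
Let $M$ be the manifold obtained from $\overline\Omega\times\mathbf S^1$ by collapsing the circles over $\Gamma$. By (a), the cone angles of $\tilde g$ along $\Gamma$ are less than $2\pi$.

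\begin{lemma}\label{Lem: axis}
The metric $\tilde g$ can be changed near $\Gamma$ into a smooth metric on $M$, with an arbitrarily small increase of $\int(R_-)^{D/2}$.
\end{lemma}

\begin{proof}
Near $\Gamma$ write $g=\mathrm dt^2+g(t)$, so that $N=t\,|\nabla N|_\Gamma+O(t^2)$. For small $c>0$, the function $N_1=t^{-c}N$ satisfies
$$\frac{\Delta N_1}{N_1}=\frac{\Delta N}N-\frac{c-c^2}{t^2}+O\Bigl(\frac ct\Bigr)\leq\frac{\Delta N}N-\frac c{2t^2}$$
on a fixed collar. Replace $N$ by $N_1$, interpolating in the outer half of the collar. This changes the scalar curvature by $O(c)$ there, and increases it in the inner half.

On $c^2/2\leq t\leq c^2$, interpolate from $g(t)$ to $g(0)$, and use the product metric for $t\leq c^2/2$. For $t\leq c^2$, both $R_g$ and $\Delta N/N$ are $O(1/t)$, and are dominated by $c/t^2$. Thus the warped metric has positive scalar curvature there, and $N_1$ is superharmonic.

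In the product region, replace $N_1$ by a smooth, concave, nondecreasing, one-homogeneous regularization of $\min\{N_1,\kappa t\}$. This is superharmonic, so the scalar curvature is at least $\min R_{g(0)}$. Since $c^{-2c}\to1$, property (a) shows that the new function equals $N_1$ near $t=c^2/2$. Near $t=0$ it equals $\kappa t$, so the metric is smooth on $M$. Let $c\to0$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{Thm: main}]
The folding map and the retraction give a map $M\to\Sigma$. As $\mathbf R^2$ is contractible, there is a smooth map $f:M\to Y$ which is the identity in the coordinates near infinity. There $\tilde e=\tilde g-g_Y$ is $O(r^{-\tau})$ with two derivatives.

On the annulus $\{\rho\leq r\leq2\rho\}$, replace $\tilde g$ by $\hat g=g_Y+\hat e$, where $\hat e=\psi(r/\rho)\tilde e$ and $\psi$ passes from $1$ to $0$. Use $g_Y$ for $r\geq2\rho$. On the annulus,
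$$R_{\hat g}+D(D-1)=\divv(\divv\hat e-\mathrm d\tr\hat e)+(D-1)\tr\hat e+O(r^{-2\tau}).$$
The trace term cancels against the change of the volume element:
$$\Bigl(\frac{(R_{\hat g})_-}{D(D-1)}\Bigr)^{D/2}\mathrm d\vol_{\hat g}=\Bigl(1-\frac{\divv(\divv\hat e-\mathrm d\tr\hat e)}{2(n+1)}+O(r^{-2\tau})\Bigr)\mathrm d\vol_{g_Y}.$$
The annulus has volume $O(\rho^{n+1})$, and $2\tau>n+1$. Smooth the metric along $\Gamma$ by Lemma \ref{Lem: axis}, and apply Theorem \ref{Thm: volume} and Lemma \ref{Lem: lapse}(d). As $\rho\to\infty$ we obtain
\begin{equation}\label{Eq: renormalized}
\int_{\{r=\rho\}}(\divv\tilde e-\mathrm d\tr\tilde e)(\nu)+2(n+1)\bigl(\vol_{\tilde g}M^\rho-\vol_{g_Y}Y^\rho\bigr)\geq-C(\ell+\eps)-o(1),
\end{equation}
where $M^\rho$ and $Y^\rho$ are the compact regions bounded by $\{r=\rho\}$.

We evaluate the left side, omitting the common factor $2\pi/\kappa$ and terms $o(1)$. Let $e=g-g_0$, and let $\oint$ denote integration over $\{r=\rho\}\subset X$ with respect to $g_0$. Since $\tilde e=e+(N^2-N_0^2)\mathrm d\theta^2$, the first term is
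$$\oint\bigl[N_0(\divv e-\mathrm d\tr e)+e(\nabla N_0,\cdot)-2\,\mathrm d(N-N_0)\bigr](\nu).$$
For the second term we use Lemma \ref{Lem: lapse}(c), the equation $\Delta_{g_0}N_0=(n+1)N_0$ and the divergence theorem. It equals
$$\oint\bigl[2\,\mathrm d(N-N_0)+(\tr e)\,\mathrm dN_0-2e(\nabla N_0,\cdot)\bigr](\nu)-2\int_\Gamma|\nabla N|+2\kappa r_0^n|\Sigma|+O(\eps).$$
The two integrals at $r=\rho$ add up to the integral in \eqref{Eq: mass}, taken relative to $(g_0,N_0)$. Its limit is $2n|\Sigma|(m-m_0)$, because $g_0-b$ and $N_0/N_b-1$ are $O(r^{-n-1})$. Hence \eqref{Eq: renormalized} becomes
$$n|\Sigma|(m-m_0)\geq\int_\Gamma|\nabla N|-\kappa r_0^n|\Sigma|-C(\ell+\eps).$$
Let $\eps\to0$, then $\ell\to0$, and then $\kappa_1\to\kappa$. By Lemma \ref{Lem: lapse}(b),
\begin{equation}\label{Eq: final}
m\geq\mathfrak m(r_0)+\frac{(n+1)r_0^2-(n-1)}{2nr_0}\Bigl(\frac{\mathcal A}{|\Sigma|}-r_0^n\Bigr)\qquad\text{for every }r_0\in(r_c,r_*).
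\end{equation}

Letting $r_0\to r_c$ proves \eqref{Eq: mass bound}. Finally, suppose that $m<m_*$ and $\mathcal A>r_m^n|\Sigma|$. Choose $r_0\in(r_m,r_*)$ with $r_0^n|\Sigma|\leq\mathcal A$. Then \eqref{Eq: final} gives $m\geq\mathfrak m(r_0)>m$, which is impossible. This proves \eqref{Eq: Penrose}.
\end{proof}

\end{document}
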